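\documentclass[11pt, reqno, oneside]{amsart}
\usepackage{amssymb, mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Hol}{{\rm Hol}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\qu}{/\kern-.7ex/}

\title[Gauged Linear Sigma Model and Segal's Theorem]{Gauged Linear Sigma Model and Segal's Theorem. The Role of Thin Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X = V\qu G$ be the classical vacuum of a gauged linear sigma model with connected reductive gauge group and no superpotential. We prove that, once a thin set of curves is removed, the space of holomorphic maps from a compact Riemann surface to $X$ has the homology of the continuous mapping space in a range growing linearly with the degree. We also construct a Fano manifold of this type for which the statement fails on the space of very free rational curves, and even on its main component. Hence the thin set cannot be replaced by a choice of components or by a freeness condition.
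\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The {\bf gauged linear sigma model (GLSM)} of Witten \cite{Witten} describes holomorphic curves in a K\"ahler manifold, the classical vacuum, by gauge fields coupled to sections of a vector bundle. For models in geometric phase, Tian and Xu \cite{TX1, TX2} constructed virtual cycles on the moduli spaces of these fields and obtained a cohomological field theory. Without superpotential the field equation is the vortex equation, and for large area the holomorphic maps into the vacuum form an open part of the vortex moduli space (see \cite{Mundet}).

A virtual cycle records intersection numbers, but it does not describe the space that carries it. The basic prediction about that space goes back to Segal \cite{Segal}, who showed that holomorphic maps of high degree from a Riemann surface to $\mb{CP}^n$ have, in low degrees, the homology of all continuous maps. Cohen, Jones and Segal \cite{CJS} proposed that this is a general phenomenon, connected with Floer theory. It is known for Grassmannians \cite{Kirwan}, and for rational curves in toric varieties \cite{Guest} and in various manifolds with a dense orbit of a solvable group \cite{BHM}. More recent results on hypersurfaces of low degree \cite{BS} and on quartic del Pezzo surfaces \cite{DLTT} are motivated by Manin's conjecture.

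For a general Fano manifold the prediction has to be corrected, because the space of holomorphic maps may have accumulating components \cite{LT}. There are two natural remedies: to keep only a distinguished component, or to keep only sufficiently free curves. In this paper we find the correction that works for GLSM vacua with an arbitrary connected gauge group, and we show that these two remedies are insufficient, even in combination.

\subsection{The main theorems}

Let $G$ be a connected complex reductive group and $V$ a finite-dimensional representation. Let $U \subset V$ be a $G$-invariant Zariski open set such that
\begin{enumerate}
\item $Z := V \smallsetminus U$ has codimension at least two;
\item $U$ is a principal $G$-bundle over a smooth quasi-projective variety $X$.
\end{enumerate}
The main case is that of the stable locus of a character, so that $X = V \qu G$ is the {\bf classical vacuum}.

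Since $U$ is $2$-connected, $X$ is simply connected and $H_2(X;\mb Z) = \pi_1(G)$. For a compact connected Riemann surface $\Sigma$ and $\beta \in H_2(X;\mb Z)$, let
\[
\Hol_\beta(\Sigma, X) \subset \Map_\beta(\Sigma, X)
\]
be the spaces of holomorphic and continuous maps of class $\beta$. The class $\beta$ determines a rational cocharacter of the center of $G$, still written $\beta$, such that the line bundle attached to a character $\chi$ of $G$ has degree $\langle \chi, \beta\rangle$. We measure the size of $\beta$ by
\[
\delta(\beta) := \min \big\{ \langle w, \beta \rangle \ \big|\ w \text{ is a weight of } V \big\}.
\]
The classes with $\delta(\beta)>0$ form the {\bf positive cone}.

\begin{defn}
A {\bf thin map} is a finite morphism $Y \to X$ from an irreducible variety which is either not surjective, or of degree at least two. For a finite set $\mc Y$ of thin maps, $\Hol^{\mc Y}_\beta(\Sigma, X)$ is the set of maps in $\Hol_\beta(\Sigma, X)$ that do not lift to any member of $\mc Y$.
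\end{defn}

This is a Zariski open subset (Lemma \ref{closed}).

\begin{thm}[Main Theorem]\label{main}
There are a finite set $\mc Y_0$ of thin maps and constants $\epsilon, C>0$ with the following property. Let $\Sigma$ have genus $g$, let $\mc Y \supset \mc Y_0$ be any finite set of thin maps, and suppose that
\[
k := \epsilon\, \delta(\beta) - C(g+1) \geq 0.
\]
\begin{enumerate}
\item {\bf (Dimension)} $\Hol^{\mc Y}_\beta(\Sigma, X)$ is an irreducible local complete intersection of the expected dimension.
\item {\bf (Homology)} The inclusion $\Hol^{\mc Y}_\beta(\Sigma, X) \to \Map_\beta(\Sigma, X)$ induces an isomorphism on $H_j(-;\mb Z)$ for all $j \leq k$.
\item {\bf (Homotopy)} If $\codim Z \geq 3$, it also induces an isomorphism on $\pi_j$ for all $j \leq k$.
\end{enumerate}
The constants depend only on $G$ and $V$. In particular they do not depend on $\mc Y$.
\end{thm}

The set $\mc Y_0$ is given explicitly in Definition \ref{Y0}. The next theorem shows that covers of degree at least two are needed in it. A map $u: \mb P^1 \to X$ is called {\bf $k$-free} if all line bundle summands of $u^*TX$ have degree at least $k$.

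For $n \geq 7$, let $X_n$ be the projective bundle of lines in $\Sym^3 \mc E$, where $\mc E$ is the rank two tautological quotient bundle on the Grassmannian of $\mb C^n$. It is a Fano manifold of dimension $2n-1$ and a vacuum for $G = GL_2 \times \mb C^*$. A curve class is described by two numbers: its degree $d$ in the Grassmannian, and its degree $4s$ against the discriminant divisor. The cone of movable curves is $\{ d, s \geq 0\}$.

\begin{thm}\label{example}
There is $s_0$ such that the following holds for every class $\beta = (d,s)$ on $X_n$ with $s \geq s_0$, and every integer $k$ with $1 \leq k \leq \min( d/2 - s,\ s/2)$. The space of $k$-free maps $\mb P^1 \to X_n$ of class $\beta$ has exactly two connected components. Exactly one of them, $M^\circ$, contains maps along which $\mc E$ is balanced, and
\[
b_2(M^\circ) = 4, \qquad b_2 \big( \Map_\beta(S^2, X_n) \big) = 3.
\]
\end{thm}

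Thus Segal's theorem fails in homological degree two, on the main component, for arbitrarily free curves, and throughout an open cone of interior curve classes. The extra class is carried by a divisor of $M^\circ$ consisting of curves that lift to a triple cover of $X_n$.

Theorem \ref{main} has two limitations. It does not treat models with a nonzero superpotential, and it says nothing about movable classes outside the positive cone. The second limitation is empty for $X_n$, and also whenever the center of $G$ is one-dimensional and acts on $V$ with positive weights.

\subsection{The method and earlier ideas}

A map to $X$ is a $G$-bundle together with a section of the associated vector bundle. When the $G$-bundle is close to semistable, the problem is linear, and we combine the work of Atiyah--Bott \cite{AB} with Aumonier's $h$-principle \cite{Aumonier}, which rests on Vassiliev's method. The difficulty lies with very unstable bundles, which can occur in bounded codimension or fill whole components. We show that this happens only for thin maps. The key step is Lemma \ref{numerical}, an inequality between the roots of $G$ and the weights of $V$.

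Estimating moduli of pairs by Harder--Narasimhan type is a standard technique; see \cite{BDW, HLN}. The morphisms $G \times_Q V' \to V$ and their Jacobians, used in Lemma \ref{numerical}, play a similar role in the work of Belkale--Kumar \cite{BK} and Ressayre \cite{Ressayre}. The removal of thin sets is modelled on Peyre's form of Manin's conjecture \cite{Peyre, LST}. Over number fields, Sawin \cite{Sawin} showed that freeness cannot replace it. The manifold $X_n$ is suggested by the classical fact that a positive proportion of classes of integral binary cubic forms are reducible \cite{Shintani}.

\subsection{Outline}

In Section \ref{sec2} we recall the gauge theoretic description of maps to $X$ and define regular maps. In Section \ref{sec3} we compare regular maps with continuous maps. In Section \ref{sec4} we show that few regular maps are thin. In Section \ref{sec5} we show that few of the irregular maps are not thin. Theorem \ref{main} is proved in Section \ref{sec6} and Theorem \ref{example} in Section \ref{sec7}.

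\section{Gauged Maps and Harder--Narasimhan Types}\label{sec2}

In this section we fix notation and recall standard facts about $G$-bundles on curves.

Fix $\Sigma$ and $\beta$ with $\delta := \delta(\beta)>0$, and abbreviate $M := \Hol_\beta(\Sigma, X)$. We call a number {\it large} if it is at least $\epsilon \delta - C(g+1)$, for positive constants $\epsilon, C$ depending only on $G$ and $V$. The minimum of finitely many large numbers is large. After increasing the constant $C$ in Theorem \ref{main}, we may assume that each large number appearing below exceeds any fixed multiple of $g+1$.

\subsection{The space of maps}

For a $G$-bundle $P \to \Sigma$ and a $G$-variety $Y$, write $Y_P = P \times_G Y$. A point of $M$ is the same as an isomorphism class of pairs $(P, u)$, where $P$ is a holomorphic $G$-bundle of topological type $\beta$ and $u \in H^0(V_P)$ misses $Z_P$. Such pairs have no automorphisms. There is an exact sequence
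\begin{equation}\label{euler}
0 \to {\rm ad}\, P \to V_P \to u^* TX \to 0.
\end{equation}
The scheme $M$ is quasi-projective. Near $u$ it is defined by $h^1(u^*TX)$ equations in a smooth germ of dimension $h^0(u^*TX)$ (see \cite[II.1]{Kollar}). Hence each component has dimension at least the {\it expected dimension}
\[
N := \deg V_P + (1-g)(\dim V - \dim G),
\]
and $M$ is a local complete intersection wherever its dimension is $N$.

\subsection{Harder--Narasimhan types}

Fix a maximal torus $T \subset G$ and a system of positive roots. Let $\mu$ be a dominant rational cocharacter of $T$, and let $\bar\mu$ be its projection to the center. Let $Q_\mu$ be the parabolic subgroup whose roots are the $\alpha$ with $\langle \alpha, \mu \rangle \geq 0$. Define
\[
\nu(\mu) := \sum_{\alpha>0} \langle \alpha, \mu \rangle, \qquad V_\mu := \bigoplus_{\langle w, \mu \rangle \geq 0} V_w.
\]
The subspace $V_\mu$ is $Q_\mu$-invariant. We use the following facts from \cite[Section 10]{AB} and \cite{RR}.
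\begin{enumerate}
\item Each $P$ of topological type $\beta$ has a {\it type} $\mu$ with $\bar\mu = \beta$, and a canonical reduction to $Q_\mu$. For every representation $E$, the filtration of $E$ by $\mu$-weights induces the Harder--Narasimhan filtration of $E_P$, and the slopes are the $\mu$-weights.
\item The stack of $G$-bundles of topological type $\beta$ is smooth and irreducible of dimension $(g-1) \dim G$. The bundles of type $\mu$ have codimension
\begin{equation}\label{codimHN}
\sum_{\langle \alpha, \mu \rangle>0} \big( \langle \alpha, \mu \rangle + g - 1 \big) \geq \nu(\mu) - \dim G.
\end{equation}
\item For each $r$, the bundles with $\nu \leq r$ form an open substack of finite type.
\end{enumerate}

Choose $C_0 \geq 1$ such that $|\langle w, \mu - \bar\mu \rangle| \leq C_0\, \nu(\mu)$ for all weights $w$ of $V$ and all dominant $\mu$.

\begin{defn}
A bundle $P$ is {\it regular} if its type satisfies $\nu(\mu) \leq \delta/2C_0$. We denote by $M^\reg \subset M$ the open set of maps whose bundle is regular.
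\end{defn}

If $P$ is regular, all slopes of $V_P$ are at least $\delta/2$. By Serre duality,
\begin{equation}\label{jets}
H^1(V_P(-D)) = 0 \quad \text{whenever } \deg D \leq \delta/2 - 2g.
\end{equation}

\section{Regular Maps}\label{sec3}

In this section we prove Segal's theorem for $M^\reg$.

\begin{prop}\label{regular}
$M^\reg$ is smooth and irreducible of dimension $N$. The inclusion $M^\reg \to \Map_\beta(\Sigma, X)$ induces isomorphisms on integral homology up to a large degree. If $\codim Z \geq 3$, the same holds for homotopy groups.
\end{prop}

For a fixed bundle we use the following special case of the main theorem of \cite{Aumonier}.

\begin{thm}[Aumonier]\label{hprinciple}
Suppose that $H^0(V_P) \to H^0(V_P|_D)$ is surjective for every effective divisor $D$ of degree $k+1$. Then the inclusion of the holomorphic sections of $U_P$ into the continuous sections of $U_P$ is an isomorphism on integral homology in degrees less than $k$.
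\end{thm}

As $P$ varies, the spaces of holomorphic sections do not form a fibration. The next lemma deals with this. Relative homology of a map means that of its mapping cylinder.

\begin{lemma}\label{families}
Let $R$ be a smooth quasi-projective variety, $p: E^\circ \to R$ a Zariski open subset of an algebraic vector bundle, and $\mc S \to R$ a topological fibre bundle. Let $E^\circ \to \mc S$ be a continuous map over $R$ which is an isomorphism on the integral homology of each fibre in degrees at most $k$. Then $H_j(\mc S, E^\circ; \mc L) = 0$ for $j \leq k$ and every local system $\mc L$ pulled back from $R$.
\end{lemma}

\begin{proof}
An algebraic map is a topological fibre bundle over a dense Zariski open subset of its target \cite[Corollaire 5.1]{Verdier}. Hence there are Zariski open sets $\emptyset = R_0 \subset R_1 \subset \cdots \subset R_l = R$ such that each $S_i = R_i \smallsetminus R_{i-1}$ is smooth of some pure codimension $c_i$, and $p$ is a fibre bundle over $S_i$. By the Serre spectral sequence,
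\[
H_j(\mc S|_{S_i}, E^\circ|_{S_i}; \mc L) = 0 \quad \text{for } j \leq k.
\]

Since $p$ is a submersion, $E^\circ|_{S_i}$ is a closed submanifold of $E^\circ|_{R_i}$ whose Thom class is pulled back from the Thom class of $S_i \subset R_i$. Cap product with this class gives
\[
H_j( E^\circ|_{R_i}, E^\circ|_{R_{i-1}}; \mc L) \cong H_{j-2c_i}(E^\circ|_{S_i}; \mc L).
\]
The same holds for the fibre bundle $\mc S$. The two isomorphisms are compatible with $E^\circ \to \mc S$, because both use the same class on $R_i$. The lemma follows by induction on $i$ from the long exact sequences.
\end{proof}

\begin{proof}[Proof of Proposition \ref{regular}]
Write the stack of regular bundles as $[R/H]$, with $R$ smooth and quasi-projective and $H$ a general linear group. Such a presentation comes from a Quot scheme after choosing a faithful representation of $G$. By \eqref{jets}, the spaces $H^0(V_P)$ form a vector bundle $E \to R$. Let $E^\circ \subset E$ be the open set of sections missing $Z_P$. As $V_P$ is globally generated, the complement of $E^\circ$ has codimension at least $\codim Z - 1$ in each fibre. We have $M^\reg = E^\circ/H$ with $H$ acting freely. Together with \eqref{euler} and \eqref{jets}, this proves the first assertion.

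Let $\mc S \to R$ be the fibre bundle of continuous sections of $U_P$. Writing $(-)_{hH}$ for the Borel construction, the inclusion factors up to homotopy as
\[
M^\reg \simeq E^\circ_{hH} \longrightarrow \mc S_{hH} \longrightarrow \Map_\beta(\Sigma, X).
\]

Consider the second map. Since $X \simeq U_{hG}$, there is a fibration $\Map_\beta(\Sigma, X) \to \Map_\beta(\Sigma, BG)$ whose fibre is the space of continuous sections of $U_P$. The space $\mc S_{hH}$ is its pullback along $R_{hH} \to \Map_\beta(\Sigma, BG)$. Let $\mc A$ be the affine space of holomorphic structures on the topological bundle, and let $\mc G$ be the complex gauge group. Then
\[
\Map_\beta(\Sigma, BG) \simeq \mc A_{h \mc G}, \qquad R_{hH} \simeq \mc A^\reg_{h\mc G}.
\]
By \eqref{codimHN}, the complement of $\mc A^\reg$ in $\mc A$ is a countable union of submanifolds of large codimension. Hence the second map has large connectivity.

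Consider the first map. By \eqref{jets}, Theorem \ref{hprinciple}, Lemma \ref{families} and the spectral sequence over $BH$, there is a large $k$ such that
\begin{equation}\label{relvan}
H_j(\mc S_{hH}, E^\circ_{hH}; \mc L) = 0 \quad \text{for } j \leq k
\end{equation}
and every local system $\mc L$ pulled back from $R_{hH}$. Taking $\mc L = \mb Z$ proves the assertion about homology.

Suppose $\codim Z \geq 3$. Then $E \smallsetminus E^\circ$ has codimension at least two. Also $U$ is $4$-connected, so the fibres of $\mc S$ are simply connected. Thus $E^\circ_{hH}$, $\mc S_{hH}$ and $R_{hH}$ have the same fundamental group, and \eqref{relvan} holds for all local systems. The relative Hurewicz theorem, applied to the universal covers, shows that the first map is $k$-connected.
\end{proof}

\section{Thin Maps among Regular Maps}\label{sec4}

In this section we prove that removing a thin set changes $M^\reg$ only in large codimension. The bound is uniform over all thin maps.

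\begin{lemma}\label{closed}
Let $B$ be a variety and $\pi: \mc Y \to \Sigma \times B$ a finite morphism. The set of $b \in B$ for which $\mc Y_b \to \Sigma$ has a section is Zariski closed.
\end{lemma}

\begin{proof}
A section is an algebra homomorphism from $\pi_* \mc O_{\mc Y}$ to the structure sheaf. Hence sections are parametrized by a scheme which is affine and of finite type over $B$. If $A$ is a discrete valuation ring, then $\Sigma \times {\rm Spec}\, A$ is normal, so a section of a finite morphism over its generic fibre extends. The scheme of sections is therefore proper over $B$.
\end{proof}

For the rest of this section, $Y \to V$ is a finite $G$-morphism of one of two kinds:
\begin{enumerate}
\item[(a)] the inclusion of a proper closed subset;
\item[(b)] a surjection of degree at least two, with $Y$ irreducible.
\end{enumerate}
The proof of the next lemma is a familiar form of Bertini's theorem; compare \cite{Kollar2}.

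\begin{lemma}\label{bertini}
Suppose that $H^0(V_P) \to V_{P,x} \oplus V_{P,x'}$ is surjective for all $x \neq x'$. Then some section of $V_P$ does not lift to $Y_P$.
\end{lemma}

\begin{proof}
Case (a) is clear. In case (b), let $V^\circ \subset V$ be a dense invariant open set over which $Y$ is \'etale. Fix $x_0 \in \Sigma$ and $v_0 \in V^\circ_{P,x_0}$, and let $A_0$ be the affine space of sections with $u(x_0) = v_0$. Let $\Omega \subset \Sigma \times A_0$ be the preimage of $V^\circ_P$ under evaluation, and let $\tilde\Omega \to \Omega$ be the \'etale cover induced by $Y_P$.

Over $\Sigma \smallsetminus \{x_0\}$, evaluation is an affine bundle over $V_P$. Since $Y_P$ is irreducible, so is $\tilde\Omega$. A point of $Y_P$ above $v_0$ defines a section of the smooth morphism $\tilde\Omega \to A_0$. Its generic fibre is therefore connected and has a rational point, so it is geometrically connected. Thus for general $u \in A_0$, the fibre $\tilde\Omega_u$ is a connected \'etale cover of degree at least two of an open subset of $\Sigma$. Such a $u$ does not lift.
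\end{proof}

\begin{lemma}\label{fixedP}
If $P$ is regular, the set $W \subset H^0(V_P)$ of sections that lift to $Y_P$ has large codimension, with constants independent of $Y$.
\end{lemma}

\begin{proof}
Since the positive cone is nonempty, we can fix a central cocharacter $\zeta: \mb C^* \to G$ with
\[
V = V^{(1)} \oplus \cdots \oplus V^{(m)},
\]
where $\zeta(t)$ acts on $V^{(j)}$ by $t^j$. The set $W$ is closed by Lemma \ref{closed} and is invariant under $\zeta$. Hence each of its irreducible components contains $0$.

Let $A$ be a line bundle of degree $a = \lfloor \delta/4m \rfloor$, and let $P_0$ be the twist of $P$ by $A^{-1}$ through $\zeta$. Then $V_{P_0} = \bigoplus_j V^{(j)}_P \otimes A^{-j}$ has all slopes at least $\delta/4 > 2g$. By Lemma \ref{bertini} it has a section $u_0 = \sum_j u_{0,j}$ which does not lift to $Y_{P_0}$. Consider the polynomial map
\[
\Phi: H^0(A) \to H^0(V_P), \qquad \Phi(f) = \sum_j f^j u_{0,j}.
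\]
If $f \neq 0$, then away from its zeros $f$ defines an isomorphism $P_0 \cong P$ carrying $u_0$ to $\Phi(f)$. A lift through a finite morphism over a dense open subset of $\Sigma$ extends to $\Sigma$. Hence $\Phi(f)$ does not lift.

So for each component $W_1$ of $W$ we have $\Phi^{-1}(W_1) = \{0\}$. The target of $\Phi$ is smooth, so
\[
0 = \dim \Phi^{-1}(W_1) \geq h^0(A) - \codim W_1.
\]
Therefore $\codim W \geq a + 1 - g$.
\end{proof}

\begin{prop}\label{thinreg}
For every thin map $Y' \to X$, the maps in $M^\reg$ that lift to $Y'$ form a closed subset of large codimension, with constants independent of $Y'$.
\end{prop}

\begin{proof}
If $Y' \to X$ is not surjective, apply Lemma \ref{fixedP} to the closure in $V$ of the preimage of its image.

Otherwise let $X' \subset X$ be a proper closed subset outside which $Y'$ is \'etale, and let $Y$ be the normalization of $V$ in the function field of $Y' \times_X U$. This is a $G$-variety of kind (b). A map that lifts to $Y'$ either lies in $X'$ or gives a section that lifts to $Y_P$. In both cases Lemma \ref{fixedP} bounds the codimension in each fibre of $E^\circ \to R$, and hence in $M^\reg$.
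\end{proof}

\section{Irregular Maps}\label{sec5}

In this section we define $\mc Y_0$ and prove that the irregular maps which do not lift to it form a set of small dimension.

\subsection{The thin set}

For a dominant rational $\mu$, consider the projective $G$-morphism
\[
\varphi_\mu: G \times_{Q_\mu} V_\mu \to V, \qquad [\gamma, v] \mapsto \gamma v.
\]
Let $Y_\mu \to V$ be the finite part of its Stein factorization. The variety $Y_\mu$ is irreducible and reduced. Only finitely many pairs $(Q_\mu, V_\mu)$ occur.

\begin{defn}\label{Y0}
We say that $\mu$ is {\it connected} if $Y_\mu \to V$ is an isomorphism. The set $\mc Y_0$ consists of the morphisms
\[
(Y_\mu \times_V U)/G \to X,
\]
for all $\mu$ which are not connected and for which the source is nonempty.
\end{defn}

Since $V$ is normal, these are thin maps.

\begin{lemma}\label{connected}
\begin{enumerate}
\item If $(P, u) \in \Hol_\beta^{\mc Y_0}(\Sigma, X)$, then the type of $P$ is connected.
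\item If $\mu$ is connected, $Q_\mu \subset Q_{\mu'}$ and $V_\mu \subset V_{\mu'}$, then $\mu'$ is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\mu$ be the type of $P$. The quotient of $V_P$ by the subbundle associated with $V_\mu$ has only negative slopes, so $u$ lies in that subbundle. Together with the canonical reduction, $u$ therefore defines a section of $(G \times_{Q_\mu} V_\mu)_P$, and hence a lift to $(Y_\mu)_P$. So $\mu$ is connected.

(2) The morphism $\varphi_\mu$ factors through $\varphi_{\mu'}$. Hence $Y_{\mu'} \to V$ has a section. A finite morphism from an irreducible reduced variety that has a section is an isomorphism.
\end{proof}

\subsection{The numerical inequality}

Counting weights with multiplicity, define
\[
c(\mu) := \nu(\mu) + \sum_{\langle w, \mu \rangle<0} \langle w, \mu \rangle = \sum_{\langle w, \mu \rangle<0} \langle w, \mu \rangle - \sum_{\langle \alpha, \mu \rangle<0} \langle \alpha, \mu \rangle.
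\]
The term $\nu(\mu)$ is roughly the codimension of the bundles of type $\mu$, and the remaining sum accounts for the excess sections of $V_P$.

\begin{lemma}\label{numerical}
Suppose that $\mu$ is connected and $\delta(\bar\mu) \geq 0$. Then $c(\mu) \geq 0$, and equality implies $\nu(\mu) = 0$.
\end{lemma}

\begin{proof}
Write $Q = Q_\mu$, $V' = V_\mu$ and $\varphi = \varphi_\mu$. For $v \in V'$, consider
\[
a_v: \mf g/\mf q \to V/V', \qquad \xi \mapsto \xi v.
\]
The differential of $\varphi$ at $[1,v]$ is surjective exactly when $a_v$ is. Since $\varphi$ is dominant and equivariant, this holds for general $v \in V'$.

Choose bases of weight vectors. The entry of $a_v$ from the root $\alpha$ to a basis vector of weight $w$ is linear in the component of $v$ of weight $w-\alpha$. It vanishes unless $\langle w - \alpha, \mu \rangle \geq 0$. A nonzero maximal minor of $a_v$ thus gives an injection $\iota$ from the basis of $V/V'$ to the roots of $\mf g/\mf q$, with $\langle w - \iota(w), \mu \rangle \geq 0$. Hence
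\[
c(\mu) = \sum_w \langle w - \iota(w), \mu \rangle - \sum_{\alpha \notin {\rm Im}\, \iota} \langle \alpha, \mu \rangle \geq 0,
\]
where all roots $\alpha$ in the last sum have $\langle \alpha, \mu \rangle<0$.

Now suppose $c(\mu) = 0$. Then $\iota$ is a bijection, so $\varphi$ is generically finite. Since $\mu$ is connected, $\varphi$ is birational. We say that a nonzero polynomial $h$ on $V'$ has weight $\tau$ if $h(tv) = \tau(t) h(v)$ for all $t \in T$. In that case $\tau$ is a sum of weights of $V'$, so $\langle \tau, \mu \rangle \geq 0$. The Jacobian $\Delta(v) = \det a_v$ has a weight whose pairing with $\mu$ is $c(\mu) = 0$. Each irreducible factor of $\Delta$ has a weight, because $T$ is connected. Therefore
\begin{equation}\label{factors}
\text{the weight of each irreducible factor of $\Delta$ pairs to zero with $\mu$.}
\end{equation}

Let $\mf n$ be the nilradical of $\mf q$ and let $L = \Lambda^{\dim \mf n} \mf g$. The line $\Lambda^{\rm top} \mf n \subset L$ has stabilizer $Q$, and its weight $\lambda$ satisfies $\langle \lambda, \mu \rangle = \nu(\mu)$. The inverse of $\varphi$ gives an equivariant rational map
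\[
V \dashrightarrow G/Q \subset \mb P(L).
\]
Represent it by a polynomial map $F: V \to L$ whose components have no common factor. Such an $F$ is unique up to a scalar, so $F(\gamma v) = \chi(\gamma)\, \gamma F(v)$ for a character $\chi$ of $G$. On $V'$ the map $F$ takes values in the line $\Lambda^{\rm top} \mf n$. It is therefore given there by a polynomial $h$ of weight $\chi + \lambda$, and $h \neq 0$ because $GV' = V$.

Let $h_1$ be an irreducible factor of $h$. As $Q$ is connected, $\{h_1 = 0\}$ is $Q$-invariant. The morphism $\varphi$ maps the divisor $G \times_Q \{ h_1 = 0\}$ into $\{F = 0\}$, which has codimension at least two. So the Jacobian vanishes on this divisor, and $h_1$ divides $\Delta$. By \eqref{factors},
\[
\langle \chi, \mu \rangle + \nu(\mu) = \langle \chi + \lambda, \mu \rangle = 0.
\]
On the other hand, $\chi$ is a character of $G$, $\lambda$ is trivial on the center, and $\chi + \lambda$ is a sum of weights of $V$. Hence
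\[
\langle \chi, \mu \rangle = \langle \chi, \bar\mu \rangle = \langle \chi + \lambda, \bar\mu \rangle \geq 0.
\]
It follows that $\nu(\mu) = 0$.
\end{proof}

\begin{lemma}\label{linear}
There is $\epsilon_0>0$ such that $c(\mu) \geq \epsilon_0\, \nu(\mu)$ for all connected $\mu$ with $\delta(\bar\mu) \geq 0$.
\end{lemma}

\begin{proof}
The dominant $\mu$ with $\delta(\bar\mu) \geq 0$ form a rational polyhedral cone. Divide it into finitely many relatively open rational cones on which the signs of all $\langle \alpha, \mu \rangle$ and $\langle w, \mu \rangle$ are constant. The functions $c$ and $\nu$ are linear on the closure of each piece.

If $\mu$ lies in a piece and $\mu'$ lies in its closure, then $Q_\mu \subset Q_{\mu'}$ and $V_\mu \subset V_{\mu'}$. By Lemma \ref{connected}(2), the closure of a piece containing a connected $\mu$ is generated by finitely many connected rational vectors. By Lemma \ref{numerical}, the inequality holds on these generators for small $\epsilon_0$. By linearity it holds on the piece.
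\end{proof}

\subsection{The dimension estimate}

\begin{prop}\label{irregular}
The set $\Hol^{\mc Y_0}_\beta(\Sigma, X) \smallsetminus M^\reg$ has dimension at most $N - \kappa$, with $\kappa$ large.
\end{prop}

\begin{proof}
Let $M_\mu \subset M$ be the set of maps whose bundle has type $\mu$. Only finitely many $M_\mu$ are nonempty. A semistable bundle has no sections if its slope is negative, and otherwise $h^0$ is at most the sum of its degree and its rank. Hence for $P$ of type $\mu$,
\[
h^0(V_P) \leq \deg V_P - \sum_{\langle w, \mu \rangle<0} \langle w, \mu \rangle + \dim V.
\]
By \eqref{codimHN}, the stack of bundles of type $\mu$ has dimension at most $g \dim G - \nu(\mu)$. Adding these bounds gives
\begin{equation}\label{dimmu}
\dim M_\mu \leq N - c(\mu) + g \dim V + \dim G.
\end{equation}
If $M_\mu$ meets the set in question, then $\mu$ is connected by Lemma \ref{connected}(1), and $\nu(\mu) > \delta/2C_0$. By Lemma \ref{linear}, $c(\mu) \geq \epsilon_0 \delta/2C_0$.
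\end{proof}

\section{Proof of the Main Theorem}\label{sec6}

In this section we combine the preceding results. We use the theorem of Hamm and L\^e \cite{HL} on the homotopical depth of complete intersections, in the following form: if $B$ is a local complete intersection of pure dimension $N$, and $B' \subset B$ is a closed subvariety of dimension at most $N - \kappa$, then the pair $(B, B \smallsetminus B')$ is $(\kappa-1)$-connected.

\begin{proof}[Proof of Theorem \ref{main}]
Put $M^{\mc Y} = \Hol_\beta^{\mc Y}(\Sigma, X)$, which is open in $M$ by Lemma \ref{closed}. By Proposition \ref{thinreg}, the set $M^{\mc Y} \cap M^\reg$ is the complement in $M^\reg$ of a closed subset of large codimension. In particular it is nonempty and irreducible of dimension $N$.

Every component of $M^{\mc Y}$ has dimension at least $N$, so by Proposition \ref{irregular} it meets $M^\reg$. Hence $M^{\mc Y}$ is irreducible of dimension $N$, and it is a local complete intersection. This proves (1).

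By the theorem of Hamm and L\^e, both inclusions
\[
M^{\mc Y} \longleftarrow M^{\mc Y} \cap M^\reg \longrightarrow M^\reg
\]
have large connectivity. They commute with the inclusions into $\Map_\beta(\Sigma, X)$. So (2) and (3) follow from Proposition \ref{regular}.
\end{proof}

\begin{rem}
Suppose that $c(\mu)>0$ whenever $\nu(\mu)>0$, $\delta(\bar\mu) \geq 0$ and $V_\mu \cap U \neq \emptyset$. The last condition is preserved when $V_\mu$ grows, so the proof of Lemma \ref{linear} applies with it in place of connectedness. Then \eqref{dimmu} shows that Theorem \ref{main} holds with $\mc Y_0 = \emptyset$. This is the case for toric varieties and for Grassmannians.
\end{rem}

\section{Very Free Curves on a Fano Manifold}\label{sec7}

In this section we prove Theorem \ref{example}. Throughout, $\Sigma = \mb P^1$.

\subsection{The model}

Let $n \geq 7$ and
\[
G = GL_2 \times \mb C^*, \qquad V = (\mb C^2)^{\oplus n} \oplus \Sym^3 \mb C^2,
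\]
where $\mb C^*$ scales the last summand. Let $U$ consist of the points whose $n$ vectors span $\mb C^2$ and whose cubic is nonzero. Then $\codim Z = 4$ and $U/G = X_n$.

Let $\mc L$ be the dual of the tautological line subbundle of $\Sym^3 \mc E$. Put $h = c_1(\mc E)$ and $\xi = c_1(\mc L) + 3h$. The line bundle $\mc L \otimes (\det \mc E)^3$ is a quotient of $\Sym^3 \mc E$, so $\xi$ is nef, and it is ample on the fibres over the Grassmannian. By \eqref{euler},
\[
c_1(X_n) = (n+6) h + 4 c_1(\mc L) = (n-6) h + 4 \xi.
\]
Hence $X_n$ is Fano.

A map $\mb P^1 \to X_n$ consists of a rank two bundle $E$ with $n$ generating sections, a line bundle $L$, and a nowhere vanishing section $f$ of $\Sym^3 E \otimes L$. Let $d = \deg E$ and let $s = 3d/2 + \deg L$ be the slope of $\Sym^3 E \otimes L$. The discriminant of $f$ has degree $4s$. We have
\[
\delta = \min(d/2, s), \qquad N = n(d+2) + 4s - 1.
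\]
Every effective divisor is defined by a semi-invariant polynomial on $V$, so it has nonnegative degree on classes with $d, s \geq 0$. Since $h$ and the discriminant are effective, these classes form exactly the movable cone.

\subsection{The strata}

For $0 \leq t \leq d$ with $t \equiv d \pmod 2$, let $M_t \subset M$ be the set of maps with
\[
E \cong \mc O(a) \oplus \mc O(a+t), \qquad a = (d-t)/2.
\]
The bundle $E$ is {\it balanced} if $t \leq 1$. Put $e = s - t/2$, which is an integer. Write
\[
f = f_0 x^3 + f_1 x^2 y + f_2 x y^2 + f_3 y^3,
\]
where $x$ and $y$ refer to the summands $\mc O(a)$ and $\mc O(a+t)$. The coefficients $f_0, f_1, f_2, f_3$ are forms of degrees $e-t$, $e$, $e+t$, $e+2t$.

\begin{lemma}\label{strata}
\begin{enumerate}
\item If $e<0$, every map in $M_t$ lies in the discriminant divisor.
\item If $e \geq 0$, then $M_t$ is irreducible of dimension $N - \min( \max(t-1, 0),\ e)$.
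\item If $f_0 = 0$ and $f_1 \neq 0$, the map is $\min(a, e+t)$-free.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In this case $f_0 = f_1 = 0$, so $y^2$ divides $f$.

(2) The stratum is the quotient of a nonempty open subset of $H^0(E)^{\oplus n} \oplus H^0(\Sym^3 E \otimes L)$ by the free action of ${\rm Aut}\, E \times \mb C^*$. We have
\begin{gather*}
h^0(E) = d+2, \qquad \dim {\rm Aut}\, E = 4 + \max(t-1, 0),\\
h^0(\Sym^3 E \otimes L) = 4s + 4 + \max(t-e-1, 0).
\end{gather*}
So $N - \dim M_t = \max(t-1,0) - \max(t-e-1,0)$, which is the stated number.

(3) Let $V' = E^{\oplus n} \oplus \mc O(e+t) \oplus \mc O(e+2t) \subset V_P$. The quotient $V_P/V'$ records the coefficients of $x^3$ and $x^2y$. Infinitesimal scaling of $f$ has image $(0, f_1)$ in this quotient, and the element $x \partial_y \in \mf{gl}_2$ has image $(f_1, 2f_2)$. So ${\rm ad}\, P \to V_P/V'$ is generically surjective. By \eqref{euler}, so is $V' \to u^*TX$. Every line bundle quotient of $u^* TX$ therefore receives a nonzero map from $V'$, and has degree at least $\min(a, e+t)$.
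\end{proof}

\subsection{Proof of Theorem \ref{example}}

The assumption on $k$ gives $s<d/2$, so $\delta = s$. Let $F_k \subset M$ be the open set of $k$-free maps. It is smooth of dimension $N$. Since $k \geq 1$, evaluation at two distinct points is a submersion $F_k \to X_n \times X_n$. Hence the maps into the discriminant divisor have codimension at least two in $F_k$.

By Lemma \ref{strata}, the general member of a component of $F_k$ then lies in the stratum with $t \leq 1$ or in the stratum with $e = 0$. The first of these strata lies in $M^\reg$. By \eqref{euler}, regular maps are $k$-free, because $k \leq \delta/2$. Let $M^\circ$ be the component of $F_k$ that contains $M^\reg$.

For $e = 0$ or $e = 1$ we have $t = 2s - 2e$ and $a = d/2 - s + e \geq k$. Moreover $f_0 = 0$, because $e - t<0$. By Lemma \ref{strata}(3), a general member of each of the strata $M_{2s}$ and $M_{2s-2}$ is $k$-free. The stratum $M_{2s}$ has dimension $N$, and it gives the second component of $F_k$. Since $t$ is upper semicontinuous, this component does not meet $M_{2s-2}$. Therefore $M_{2s-2} \cap F_k$ is a divisor in $M^\circ$.

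For large $s$ this divisor is disjoint from $M^\reg$, since $V_P$ has a summand of negative degree along it. Every other stratum that meets $D := M^\circ \smallsetminus M^\reg$ has either $e<0$, or $e \geq 2$ and $t \geq 3$. So $D$ has exactly one irreducible component of codimension one, and $H^2_D(M^\circ; \mb Q) \cong \mb Q$.

We now compute the Betti numbers. The set $U$ is $6$-connected, so $\Map_\beta(S^2, X_n)$ and $\Map_\beta(S^2, BG)$ have the same cohomology in degrees at most four. By \cite{AB}, the rational cohomology of the latter is a polynomial ring on the classes $c_1(E)$, $c_1(L)$, $c_2(E)$ taken at a base point, and the integral of $c_2(E)$ over $S^2$. These have degrees $2, 2, 4, 2$. Hence $b_1 = 0$ and $b_2 = 3$. By Proposition \ref{regular}, for large $s$ the inclusion of $M^\reg$ into $\Map_\beta(S^2, X_n)$ is an isomorphism on $H^1$ and $H^2$.

Consider the exact sequence with rational coefficients
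\[
0 = H^1(M^\reg) \to H^2_D(M^\circ) \to H^2(M^\circ) \to H^2(M^\reg).
\]
The last map is surjective, because all classes in $H^2(M^\reg)$ are restricted from the mapping space. Therefore $b_2(M^\circ) = 1 + 3 = 4$. \qed

\begin{rem}
Along $M_{2s}$ and $M_{2s-2}$ the cubic $f$ has the linear factor $y$. These maps lift to the triple cover of $X_n$ that parametrizes a cubic together with one of its roots, and $e$ counts the points at which that root becomes multiple. This cover is a member of $\mc Y_0$. Removing the maps that lift to it deletes both the second component and the divisor responsible for the extra cohomology class, in agreement with Theorem \ref{main}.
\end{rem}

\begin{thebibliography}{DLTT25}

\bibitem[AB83]{AB} M.~Atiyah and R.~Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A \textbf{308} (1983), 523--615.

\bibitem[Aum21]{Aumonier} A.~Aumonier, \emph{An h-principle for complements of discriminants}, Geom. Topol. \textbf{29} (2025); arXiv:2112.00326.

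\bibitem[BDW96]{BDW} A.~Bertram, G.~Daskalopoulos and R.~Wentworth, \emph{Gromov invariants for holomorphic maps from Riemann surfaces to Grassmannians}, J. Amer. Math. Soc. \textbf{9} (1996), 529--571.

\bibitem[BHM01]{BHM} C.~Boyer, J.~Hurtubise and R.~J.~Milgram, \emph{Stability theorems for spaces of rational curves}, Internat. J. Math. \textbf{12} (2001), 223--262.

\bibitem[BK06]{BK} P.~Belkale and S.~Kumar, \emph{Eigenvalue problem and a new product in cohomology of flag varieties}, Invent. Math. \textbf{166} (2006), 185--228.

\bibitem[BS20]{BS} T.~Browning and W.~Sawin, \emph{A geometric version of the circle method}, Ann. of Math. \textbf{191} (2020), 893--948.

\bibitem[CJS00]{CJS} R.~Cohen, J.~Jones and G.~Segal, \emph{Stability for holomorphic spheres and Morse theory}, Contemp. Math. \textbf{258} (2000), 87--106.

\bibitem[DLTT25]{DLTT} R.~Das, B.~Lehmann, S.~Tanimoto and P.~Tosteson, \emph{Homological stability and Manin's conjecture}, preprint, 2025.

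\bibitem[Gue95]{Guest} M.~Guest, \emph{The topology of the space of rational curves on a toric variety}, Acta Math. \textbf{174} (1995), 119--145.

\bibitem[HL90]{HL} H.~Hamm and L\^e D\~ung Tr\'ang, \emph{Rectified homotopical depth and Grothendieck conjectures}, The Grothendieck Festschrift II, Birkh\"auser, 1990, 311--351.

\bibitem[HLN14]{HLN} Q.~P.~H\^o, V.~B.~L\^e H\`ung and B.~C.~Ng\^o, \emph{Average size of 2-Selmer groups of elliptic curves over function fields}, Math. Res. Lett. \textbf{21} (2014), 1305--1339.

\bibitem[Kir86]{Kirwan} F.~Kirwan, \emph{On spaces of maps from Riemann surfaces to Grassmannians and applications to the cohomology of moduli of vector bundles}, Ark. Mat. \textbf{24} (1986), 221--275.

\bibitem[Kol96]{Kollar} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol15]{Kollar2} J.~Koll\'ar, \emph{The Lefschetz property for families of curves}, Contemp. Math. \textbf{654} (2015), 143--154.

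\bibitem[LST22]{LST} B.~Lehmann, A.~Sengupta and S.~Tanimoto, \emph{Geometric consistency of Manin's conjecture}, Compos. Math. \textbf{158} (2022), 1375--1427.

\bibitem[LT19]{LT} B.~Lehmann and S.~Tanimoto, \emph{Geometric Manin's conjecture and rational curves}, Compos. Math. \textbf{155} (2019), 833--862.

\bibitem[Mun00]{Mundet} I.~Mundet i Riera, \emph{A Hitchin--Kobayashi correspondence for K\"ahler fibrations}, J. Reine Angew. Math. \textbf{528} (2000), 41--80.

\bibitem[Pey03]{Peyre} E.~Peyre, \emph{Points de hauteur born\'ee, topologie ad\'elique et mesures de Tamagawa}, J. Th\'eor. Nombres Bordeaux \textbf{15} (2003), 319--349.

\bibitem[Res10]{Ressayre} N.~Ressayre, \emph{Geometric invariant theory and the generalized eigenvalue problem}, Invent. Math. \textbf{180} (2010), 389--441.

\bibitem[RR84]{RR} S.~Ramanan and A.~Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. \textbf{36} (1984), 269--291.

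\bibitem[Saw20]{Sawin} W.~Sawin, \emph{Freeness alone is insufficient for Manin--Peyre}, preprint, 2020.

\bibitem[Seg79]{Segal} G.~Segal, \emph{The topology of spaces of rational functions}, Acta Math. \textbf{143} (1979), 39--72.

\bibitem[Shi72]{Shintani} T.~Shintani, \emph{On Dirichlet series whose coefficients are class numbers of integral binary cubic forms}, J. Math. Soc. Japan \textbf{24} (1972), 132--188.

\bibitem[TX18]{TX1} G.~Tian and G.~Xu, \emph{Gauged linear sigma model in geometric phases. I}, arXiv:1809.00424.

\bibitem[TX24]{TX2} G.~Tian and G.~Xu, \emph{Gauged linear sigma model in geometric phase. II. The virtual cycle}, preprint, 2024.

\bibitem[Ver76]{Verdier} J.-L.~Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. \textbf{36} (1976), 295--312.

\bibitem[Wit93]{Witten} E.~Witten, \emph{Phases of $N=2$ theories in two dimensions}, Nuclear Phys. B \textbf{403} (1993), 159--222.

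\end{thebibliography}

\end{document}
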